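\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bbQ}{\bar{\mathbb Q}}
\newcommand{\sH}{\mathcal H}
\newcommand{\sP}{\mathcal P}
\newcommand{\bfC}{\mathbf C}
\newcommand{\tY}{\tilde Y}
\newcommand{\tH}{\tilde{\mathcal H}}
\newcommand{\inrd}{\mathrm{in,rd}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Effective levels for Modular Towers]{Effective levels for Modular Towers\\ and effective torsion bounds over a curve}
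\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bailey and Fried asked for an explicit level beyond which a Modular Tower has no points over a given number field $K$. For four branch points, Cadoret and Tamagawa showed that such a level exists. This is a case of their bound on $p$-primary torsion in one-parameter families of abelian varieties. Their proof uses the finiteness of the rational points on a curve of genus at least 2, and it gives no way to find the level.

We make both results effective, with no unproved hypothesis. Level $k$ has no $K$ points once $k>c\log(2|\Delta_K|)$, where an algorithm computes $c$ from the group, the prime and $[K:\bQ]$. For any abelian scheme over any curve, the $p$-primary torsion of the $K$-rational fibers has order at most $(2|\Delta_K|)^c$, again with $c$ computable. We do not need to find the rational points of any intermediate level. Instead we compare a putative point with the cusps, through a Kodaira--Parshin family.
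\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview, earlier work and conventions}

Fix a prime $p$ and a number field $K$. Manin \cite{Ma69} proved that the modular curves $Y_1(p^k)$ have no $K$ points for large $k$. Fried's Modular Towers \cite{Fr95} turn this into a statement about the Inverse Galois Problem.

A finite group $G$ of order divisible by $p$ has a universal $p$-Frattini cover, with characteristic quotients $G=G_0\leftarrow G_1\leftarrow\cdots$ (\S\ref{groups}). Take $r$ conjugacy classes $\bfC$ whose elements have order prime to $p$; these are called $p'$ classes. The reduced inner Hurwitz spaces $\sH(G_k,\bfC)^{\inrd}$ form a tower of varieties of dimension $r-3$. A regular realization of $G_k$ over $K$ with classes $\bfC$ gives a $K$ point at level $k$. Dihedral groups with four involutions give back the modular curves.

The arithmetic half of the Main Problem of Bailey and Fried \cite[Prob.~1.1]{BF02} asks for an \emph{explicit} level at which the $K$ points have disappeared. Their paper concentrates on $r=4$. It shows for a tower attached to $A_5$ that such a level exists, without locating it. Here we locate it, for $r=4$ and for every group allowed in their problem.

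\subsection{Summary of the results}
Let $\Delta_K$ be the discriminant of $K$, and put
$$\delta(K)=2|\Delta_K|\ge 2.$$

\begin{thm}\label{mainMT}
There is an algorithm that takes a centerless finite group $G$, a prime $p$ dividing $|G|$ and an integer $d\ge1$, and returns a number $c$ with the following property. For every number field $K$ with $[K:\bQ]\le d$, and every four $p'$ classes $\bfC$ of $G$,
$$\sH(G_k,\bfC)^{\inrd}(K)=\emptyset\quad\text{for all }k>c\log\delta(K).$$
\end{thm}

The restriction to $p'$ classes disappears in the application to regular realizations.

\begin{cor}\label{mainRIGP}
One can compute $c$ so that, for $[K:\bQ]\le d$ and $k>c\log\delta(K)$, every regular realization of $G_k$ over $K$ has at least five branch points.
\end{cor}

The method is not special to Hurwitz spaces. It gives an effective form of the theorem of Cadoret and Tamagawa \cite{CT12} for every one-parameter family of abelian varieties.

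\begin{thm}\label{mainAV}
Let $A$ be an abelian scheme over a smooth geometrically connected curve $U$ over a number field $K_0$. From $A$, a prime $p$ and an integer $d$, an algorithm computes $k_0$ and $c$ with the following properties. Let $K\supset K_0$ have degree at most $d$ over $\bQ$, and let $u\in U(K)$.
\begin{enumerate}
\item[(a)] $|A_u(K)[p^\infty]|\le\delta(K)^c$.
\item[(b)] If $A_u(K)$ has a point of order $p^{k_0}$, or if $U$ has genus at least $2$, then the whole torsion group satisfies $|A_u(K)_{\tors}|\le\delta(K)^c$.
\end{enumerate}
\end{thm}

\subsection{Where earlier proofs lose effectivity}
The known route is that of \cite[Thm.~6.1]{BF02}. Suppose all components of some level have genus at least 2. By Faltings's theorem that level has finitely many $K$ points. Each of them has a prime of good reduction, and the Weil bound at that prime limits how far up the tower the point lifts.

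Fried studied the required genus growth through the cusps \cite{Fr06}. Cadoret and Tamagawa proved it for the torsion covers of any abelian scheme over a curve \cite{CT12}. They then proved that the gonality grows, and obtained a bound depending on $K$ only through its degree \cite{CT13}. This settled the existence of the level when $r=4$. Ji, Song and Xie recently gave new proofs \cite{JSX26}. Looper and Yap proved the torsion conjecture over function fields of characteristic 0 \cite{LY26}. Gao and Gu obtained bounds over number fields from a conjecture of Szpiro type \cite{GG26}. For a survey of the Hurwitz space side see \cite{De26}.

In the unconditional proofs over number fields, the level depends on the primes of good reduction of finitely many \emph{unknown} points. A bound on the number of these points does not help. A bound on their heights would, but that is the effective Mordell problem. For elliptic curves the difficulty is bypassed by special properties of modular curves \cite{Ma69,Me96}. A general Hurwitz curve is not a modular curve, and those properties are not available for it.

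\subsection{Comparing an unknown point with the cusps}
By the Weil bound, a point that lifts very high reduces to a cusp at \emph{every} small prime. The cusps are known points. This is the extra information we use.

Let $x$ be such a point, on a level of genus at least 2. The completed curve carries a non-isotrivial abelian scheme $\sP$, from the Kodaira--Parshin construction. It is unrelated to the tower and does not degenerate at the cusps. So $\sP_x$ has good reduction outside a fixed set of primes, however large the height of $x$ is. At each small prime its Frobenius trace is that of the fiber at some cusp. This forces $\sP_x$ to be isogenous to the fiber at one cusp. The isogeny estimates then bound the height of $x$. Section~\ref{small} carries this out. Section~\ref{towers} finds a suitable level of genus at least 2, allowing for isotrivial factors. Section~\ref{MT} treats Modular Towers.

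The tools are those of Parshin \cite{Pa68}, Faltings \cite{Fa83}, and Masser and W\"ustholz \cite{MW93}. Prop.~\ref{traces} adapts Faltings's lemma that finitely many traces determine a Galois representation. The principle that one known member of an isogeny class controls the heights of the others also underlies the work of Alp\"oge \cite{Al21} and of Alp\"oge and Lawrence \cite{AL24}. In their work, the difficulty is to produce that member. In a tower, the cusps supply it. Thm.~\ref{avoid} is also close in spirit to Stoll's results on finite subschemes and descent \cite{St07}.

\subsection{What this paper does not prove}
We do not prove the Main Conjecture for $r\ge5$. There we only treat branch points that move along a curve (Prop.~\ref{anyr}). The constant $c$ is the output of an algorithm, not a closed formula, and we expect it to be far too large for practical use. Our bounds involve $\Delta_K$, whereas the ineffective bounds of \cite{CT13} involve only $[K:\bQ]$. Finally, we do not decide which of the low levels have $K$ points.

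\subsection{Conventions on computation}\label{conv}
Number fields are subfields of a fixed $\bbQ$. The \emph{degree} of a number field or of a point means its degree over $\bQ$. A \emph{curve} is smooth of pure dimension 1, and may be disconnected or empty. Its \emph{components} are the geometric ones. Genus and gonality refer to their projective models. The letter $S$ denotes a finite set of rational primes, and $Nv$ is the norm of a prime $v$.

Varieties and morphisms are given by equations. \emph{Computable} means produced by an algorithm from the stated data. The letter $c$ denotes a computable constant, which may increase from line to line. It never depends on $K$ except through the bound $d$ on its degree.

We use the standard algorithms over finitely generated fields of characteristic 0. These compute components, normalizations, quotients by finite groups, Riemann--Roch spaces, Jacobians and torsion subschemes. Elimination theory decides first order statements over $\bbQ$, for instance whether a curve has gonality at most $\gamma$. We also use two routine principles.

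\smallskip
\noindent\emph{Enumeration.} Suppose an object is given by finitely many equations, is known to exist, and has decidable defining properties. Then it can be found by listing all candidates.

\smallskip
\noindent\emph{Spreading out.} Finitely many varieties and morphisms over $K_0$ extend over $\mathcal O_{K_0}[1/S]$ for a computable $S$. Smoothness, finiteness and group laws are preserved. To find $S$, clear the denominators in the polynomial identities that certify these properties.

\section{Results used from the literature}

\subsection{Discriminants and small Frobenius primes}

\begin{fact}[{\cite[\S1]{Se81}}]\label{disc}
Let $K$ have degree at most $d$. Let $L/K$ have degree at most $m$ and be unramified outside the primes over $S$. Then $\delta(L)\le\delta(K)^c$, with $c$ computable from $d$, $m$ and $S$.
\end{fact}

\begin{fact}[{\cite[Thm.~1.1]{LMO79}}]\label{cheb}
There is an absolute, effectively computable constant $c_0$ with this property. For any Galois extension $L/K$ of number fields, each conjugacy class of $\Gal(L/K)$ is the Frobenius class of a prime $v$ of $K$ that is unramified in $L$ and has $Nv\le2|\Delta_L|^{c_0}$.
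\end{fact}

\subsection{Isogenies and heights}
Write $h_F$ for the stable Faltings height and $h$ for the absolute logarithmic Weil height.

\begin{fact}[\cite{Fa83}]\label{tate}
The rational $\ell$-adic Tate module of an abelian variety over a number field is semisimple. Two abelian varieties whose rational Tate modules are isomorphic are isogenous.
\end{fact}

\begin{fact}[{\cite{MW93}, \cite[Thm.~1.4]{GR14}}]\label{isog}
Let $P$ and $P'$ be $n$-dimensional abelian varieties over a number field of degree at most $d$. Suppose they are isogenous over $\bbQ$ and $h_F(P')\le H'$. Then there is an isogeny $P'\to P$ over $\bbQ$ of degree at most $\kappa$, an explicit function of $n$, $d$ and $H'$. Consequently $h_F(P)\le H'+\frac12\log\kappa$.
\end{fact}

The last inequality is the isogeny formula of \cite{Fa83}. It does not matter whether the estimate is quoted for isogenies over the base field or over $\bbQ$: all of them are defined over the field of 3-division points of $P\times P'$ \cite{Si92}.

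Let $P$ be principally polarized of dimension $n$, and let $\mathcal L$ be a symmetric line bundle giving the polarization. A theta structure for $\mathcal L^{16}$ gives the \emph{theta-null point} $\theta(P)\in\bP^{16^n-1}$. It determines the polarized variety $P$ \cite{Mu66}. We use the coordinates of \cite{Pz12}.

\begin{fact}[{\cite[Cor.~1.3]{Pz12}}]\label{theta}
There is a constant $\beta$, computable from $n$, such that for all such $P$ over $\bbQ$,
$$h(\theta(P))\le\beta\max(1,h_F(P))\quad\text{and}\quad h_F(P)\le\beta\max(1,h(\theta(P))).$$
\end{fact}

\subsection{Two geometric results}

\begin{fact}[Kodaira--Parshin; see \cite{Pa68,MD85}]\label{KP}
Let $C$ be a connected projective curve of genus at least $2$ over $\bbQ$. There are a connected finite \'etale cover $C'\to C$ and a non-isotrivial smooth projective family of curves of genus at least $2$ over $C'$.
\end{fact}

\begin{fact}[{\cite{CT13}; see also \cite[\S1.1 and App.~A]{JSX26}}]\label{gon}
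Let $A$ be an abelian scheme over a connected curve over $\bbQ$. Suppose its geometric generic fiber has no nonzero isotrivial abelian subvariety. Then, for any $\gamma$ and all large $a$, every component of the curve of points of exact order $p^a$ on $A$ has gonality greater than $\gamma$.
\end{fact}

We need no effective form of Fact~\ref{gon}. It only guarantees that an enumeration stops.

\subsection{The bound at one good prime}
For $i\in\{0,1\}$, let $\mu_n^{\otimes i}$ be the group scheme $\bZ/n$ if $i=0$, and $\mu_n$ if $i=1$.

\begin{lem}\label{weil}
Let $A$ be a $g$-dimensional abelian variety over a number field $K$, with good reduction at a prime $v$ over $\ell$.
\begin{enumerate}
\item[(a)] If $\mu_n^{\otimes i}$ embeds in $A$ over $K$ and $\ell\nmid n$, then $n\le(2Nv)^{2g}$.
\item[(b)] If $\ell>[K:\bQ]+1$, then $|A(K)_{\tors}|\le(2Nv)^{2g}$.
\end{enumerate}
\end{lem}

\begin{proof}
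Put $q=Nv$, and let $\pi$ be the Frobenius endomorphism of the reduction. Its eigenvalues have absolute value $\sqrt q$. So $\pi-q^i$ is an isogeny, of degree at most $(q+\sqrt q)^{2g}\le(2q)^{2g}$. In (a) its kernel contains a point of order $n$. In (b) the ramification index of $v$ is less than $\ell-1$, so reduction embeds $A(K)_{\tors}$ in $\ker(\pi-1)$ \cite[Appendix]{Ka81}.
\end{proof}

\section{A small prime at which a point avoids the cusps}\label{small}

The next theorem is what replaces an effective Mordell theorem. Nothing is assumed about the height of $x$.

\begin{thm}\label{avoid}
Let $X$ be an affine curve over $K_0$, all of whose components have genus at least $2$. Let $f_1,\dots,f_s$ be regular functions on $X$. From these data, $S$ and $d$, one can compute $c$ with the following property. For each $K\supset K_0$ of degree at most $d$ and each $x\in X(K)$, there is a prime $v$ of $K$ such that
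\begin{equation}\label{good}
v\text{ is not over }S,\quad\text{and}\quad f_1(x),\dots,f_s(x)\text{ are integral at }v,
\end{equation}
and $Nv\le\delta(K)^c$.
\end{thm}

The proof occupies the next three subsections.

\subsection{Traces that match one of several abelian varieties}
A point may reduce to different cusps at different primes. So the index $i$ below must be allowed to depend on $v$.

\begin{prop}\label{traces}
From $n$, $m$, $d$ and $S$ one can compute $c_1$ with the following property. Let $K$ have degree at most $d$. Let $P,P_1,\dots,P_m$ be $n$-dimensional abelian varieties over $K$, with good reduction at all primes not over $S$. Suppose that for each such prime $v$ with $Nv\le\delta(K)^{c_1}$, the Frobenius trace of $P$ at $v$ equals that of some $P_i$. Then $P$ is isogenous over $\bbQ$ to one of the $P_i$.
\end{prop}

\begin{proof}
We may enlarge $S$ to contain 2. Let $T,T_1,\dots,T_m$ be the 2-adic Tate modules. For $\sigma$ in the absolute Galois group $G_K$, put
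$$F(\sigma)=\prod_{i=1}^m\bigl(\tr(\sigma|T)-\tr(\sigma|T_i)\bigr).$$
We first show that $F$ vanishes identically.

Let $W=\bigotimes_{i=1}^m(T\oplus T_i)$, a lattice of rank $N=(4n)^m$. Let $\epsilon\in\End(W)$ be the tensor product of the maps that are $1$ on $T$ and $-1$ on $T_i$. Then
\begin{equation}\label{linear}
F(\sigma)=\tr(\epsilon\sigma|W).
\end{equation}
Let $R$ be the $\bZ_2$-span of the image of $G_K$ in $\End(W)$. It is a $\bZ_2$-algebra, free of rank at most $N^2$. The homomorphism $G_K\to(R/2R)^*$ cuts out a Galois extension $L/K$. This extension has degree at most $2^{N^2}$ and is unramified outside the primes over $S$.

Let $L'$ be $L$ with the $\ell^{d+1}$th roots of 1 adjoined for all $\ell\in S$. Each $\ell\in S$ has ramification index greater than $d$ in $L'$. So every prime of $K$ over $S$ ramifies in $L'$. Choose $c_1$, using Fact~\ref{disc}, so that $2|\Delta_{L'}|^{c_0}\le\delta(K)^{c_1}$.

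Let $\Phi\subset G_K$ consist of all Frobenius elements at all primes $v$ not over $S$ with $Nv\le\delta(K)^{c_1}$. By Fact~\ref{cheb} for $L'/K$, the set $\Phi$ maps onto $\Gal(L/K)$. So the image of $\Phi$ spans $R/2R$, and by Nakayama's lemma it spans $R$. By hypothesis $F$ vanishes on $\Phi$. The right side of \eqref{linear} is a linear function on $R$. Hence $F$ vanishes on all of $G_K$.

Now let $\mathbf G$ be the Zariski closure of the image of $G_K$ in the algebraic group $\GL(T)\times\prod_i\GL(T_i)$ over $\bQ_2$. Then $F$ is a regular function that vanishes on $\mathbf G$. The identity component $\mathbf G^0$ is irreducible, so one factor of $F$ vanishes on $\mathbf G^0$. Thus $T$ and some $T_i$ have the same character on an open subgroup of $G_K$. By Fact~\ref{tate}, $P$ and $P_i$ are isogenous over the corresponding finite extension of $K$.
\end{proof}

\subsection{An abelian scheme over the completed curve}

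\begin{lem}\label{family}
Let $C$ be a connected projective curve of genus at least $2$ over $\bbQ$. One can compute a principally polarized abelian scheme $\sP\to C$ for which there are algorithms to do the following.
\begin{enumerate}
\item[(a)] Given $z\in C(\bbQ)$, find an upper bound for $h_F(\sP_z)$.
\item[(b)] Given $H$ and $d$, find a finite set containing every $x\in C(\bbQ)$ of degree at most $d$ with $h_F(\sP_x)\le H$.
\end{enumerate}
Here degrees refer to a fixed model of $C$ over a number field.
\end{lem}

\begin{proof}
Take the relative Jacobian of the family in Fact~\ref{KP}, and let $\sP$ be its Weil restriction along $C'\to C$. The fiber $\sP_x$ is the product of the Jacobians at the points over $x$. A principally polarized abelian variety has only finitely many indecomposable polarized factors. So by Torelli's theorem, the fibers of $\sP$ are not all isomorphic as polarized varieties.

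After pullback to a connected finite \'etale cover $\varpi:C^\theta\to C$, any principally polarized abelian scheme over $C$ has a symmetric line bundle $\mathcal L$ giving its polarization, and a theta structure for $\mathcal L^{16}$. The theta-null points of the fibers then define a morphism $\theta$ from $C^\theta$ to projective space. This morphism is computable from the generic fiber: find the sections of $\mathcal L^{16}$, find the action of the torsion points on them, form the theta basis, and evaluate at the origin. For our $\sP$ it is nonconstant. So enumeration finds a principally polarized $\sP\to C$ with $\theta$ nonconstant, hence finite.

Part (a) follows from Fact~\ref{theta}. For (b), let $x$ be as stated and let $\varpi(y)=x$. Then $\theta(y)$ has computably bounded degree. By Fact~\ref{theta} it also has computably bounded height. List the finitely many points of projective space within these bounds. Take their preimages under $\theta$, and apply $\varpi$.
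\end{proof}

\subsection{Proof of Thm.~\ref{avoid}}
We may replace $K_0$ by a computable finite extension $K_1$, and $K$ by $KK_1$. Indeed, $\delta(KK_1)\le\delta(K)^c$ by Fact~\ref{disc}. Also, a prime of $KK_1$ satisfying \eqref{good} restricts to a prime of $K$ that satisfies \eqref{good} and has no larger norm.

So we may treat one component at a time and assume $X$ is geometrically connected. Let $C$ be its projective model. We may also assume that the points $z_1,\dots,z_m$ of $C\setminus X$, and the abelian scheme $\sP$ of Lem.~\ref{family}, are defined over $K_0$. Let $n$ be the relative dimension of $\sP$. Enlarge $S$ so that the following hold over $\mathcal O_{K_0}[1/S]$.
\begin{itemize}
\item $C$ extends to a smooth projective curve $\mathcal C$.
\item $\sP$ extends to an abelian scheme over $\mathcal C$.
\item Each $f_j$ is regular on the complement in $\mathcal C$ of the sections $z_i$.
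\end{itemize}

Let $c_1$ be the constant of Prop.~\ref{traces}, and take $x\in X(K)$. If some $v$ with $Nv\le\delta(K)^{c_1}$ satisfies \eqref{good}, we are done. Assume there is none.

Since $\mathcal C$ is projective, $x$ extends to a section over $\mathcal O_K[1/S]$. So $\sP_x$, like each $\sP_{z_i}$, has good reduction at all primes not over $S$. Let $v$ be such a prime with $Nv\le\delta(K)^{c_1}$. Some $f_j(x)$ is not integral at $v$, so $x\equiv z_i\bmod v$ for some $i$. The reductions of $\sP_x$ and $\sP_{z_i}$ at $v$ are then the same abelian variety over the residue field. They have the same Frobenius trace.

By Prop.~\ref{traces}, $\sP_x$ is isogenous over $\bbQ$ to some $\sP_{z_i}$. Fact~\ref{isog} and Lem.~\ref{family}(a) give $h_F(\sP_x)\le H$, where $H$ is computable and depends on $K$ only through $d$. By Lem.~\ref{family}(b), $x$ lies in a computable finite set $\Sigma\subset X(\bbQ)$.

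For each $x'\in\Sigma$, choose a prime $\ell(x')\notin S$ such that all $f_j(x')$ are integral at every prime over $\ell(x')$. Any prime $v$ of $K$ over $\ell(x)$ satisfies \eqref{good}. Its norm is at most $\max_{x'\in\Sigma}\ell(x')^d$. As $\delta(K)\ge2$, this is at most $\delta(K)^c$ for a computable $c\ge c_1$. \qed

\section{Towers that carry torsion}\label{towers}

A $K$ point of a reduced Hurwitz curve need not come with a $K$-rational ordering of the branch points. Ordering them extends $K$ by bounded degree, but we have no control over the discriminant of the extension. So Thm.~\ref{avoid} must be applied to the reduced curve itself. This is the reason for the group $\Gamma$ below, and for using gonality in place of genus.

\begin{defn}\label{deftower}
A \emph{torsion tower} over $K_0$, for the prime $p$ and a twist $i\in\{0,1\}$, consists of the following.
\begin{enumerate}
\item[(a)] Affine curves $\tY_k$, $k\ge0$, with finite \'etale maps $\tY_{k+1}\to\tY_k$ and compatible actions of a finite group $\Gamma$. We put $Y_k=\tY_k/\Gamma$.
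\item[(b)] An abelian scheme $A$ over $\tY_0$.
\item[(c)] For each $k$, an embedding $\tau_k$ of $\mu_{p^k}^{\otimes i}$ in the pullback of $A$ to $\tY_k$.
\end{enumerate}
The tower is \emph{computable} if (b) is given and the data (a) can be computed for each $k$.
\end{defn}

The group $\Gamma$ need not act on $A$. Let $g$ bound the dimensions of the fibers of $A$.

\subsection{A level where points of bounded degree lie on hyperbolic components}
Some components may have small genus at every level, because $A$ may have an isotrivial part. We show that these components eventually have no points of bounded degree.

\begin{prop}\label{level}
Given a computable torsion tower and $d$, one can compute $k_0$ such that every point of degree at most $d$ on $Y_{k_0}$ lies on a component of genus at least $2$.
\end{prop}

\begin{proof}
Put $e=|\Gamma|$. We first find, over $\bbQ$, an abelian subscheme $B\subset A$, a finite surjective map of curves $U'\to\tY_0$, and an integer $a\ge1$, with two properties.
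\begin{enumerate}
\item[(i)] The pullback of $B$ to each component of $U'$ is constant, by a given isomorphism.
\item[(ii)] Every component of the curve $E$ of points of exact order $p^a$ on $A/B$ has gonality greater than $2e$.
\end{enumerate}
Such data exist. On each component of $\tY_0$, take for $B$ the largest isotrivial abelian subscheme. By Poincar\'e reducibility $A/B$ has no isotrivial part, and Fact~\ref{gon} applies. The curve $E$ is a union of components of $A[p^a]/B[p^a]$, so both properties are decidable. Enumeration therefore finds the data, over some number field $K_1\supset K_0$.

Next we bound the torsion in $B$. Choose a prime $\ell\ne p$ such that the finitely many constant abelian varieties in (i) have good reduction at all primes of $K_1$ over $\ell$. Let $u\in\tY_0(K')$, with $K'$ of degree at most $ed$. Then $u$ lifts to $U'$ over a field $K''\supset K'K_1$ of computably bounded degree. Over $K''$, the fiber $B_u$ is one of those constant varieties. Apply Lem.~\ref{weil}(a) at a prime of $K''$ over $\ell$. It gives a computable $b\ge1$, independent of $u$, such that
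\begin{equation}\label{noB}
\mu_{p^b}^{\otimes i}\text{ does not embed in }B_u\text{ over }K'K_1.
\end{equation}

Put $k_0=a+b$. Let $y$ be a point of degree at most $d$ on $Y_{k_0}$. It lifts to $\tilde y\in\tY_{k_0}(K')$ with $K'$ of degree at most $ed$. Let $\tilde D$ be the component containing $\tilde y$, and let $u$ be the image of $\tilde y$ in $\tY_0$. At $\tilde y$, the image of $\tau_{k_0}$ is a cyclic subgroup of $A_u$ of order $p^{k_0}$. By \eqref{noB} it meets $B_u$ in a group of order less than $p^b$. So its image in $(A/B)_u$ has order greater than $p^a$.

Over $\bbQ$, choose a generator of $\mu_{p^{k_0}}^{\otimes i}$. Then $\tau_{k_0}$ gives a section over $\tilde D$ of the finite \'etale group scheme $(A/B)[p^{k_0}]$. Its order is constant on $\tilde D$, hence greater than $p^a$ everywhere. A suitable multiple has exact order $p^a$. It maps $\tilde D$ onto a component of $E$.

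A curve has gonality at least that of any curve it covers. So $\tilde D$ has gonality greater than $2e$. The component $D$ containing $y$ is the image of $\tilde D$ under a map of degree at most $e$. Hence $D$ has gonality greater than 2, and therefore genus at least 2.
\end{proof}

\subsection{The effective level}

\begin{thm}\label{towerthm}
Take a computable torsion tower, an integer $d$ and a set $S$. Let $k_0$ be any level with the property in Prop.~\ref{level}. One can compute $c$ so that the following hold for all $K\supset K_0$ of degree at most $d$.
\begin{enumerate}
\item[(a)] Let $k\ge k_0$ and $y\in Y_k(K)$. Lift $y$ to $\tilde y\in\tY_k(K')$ with $[K':K]\le|\Gamma|$, and let $u\in\tY_0(K')$ be its image. Then $A_u$ has good reduction at a prime $w$ of $K'$, not over $S$, with $Nw\le\delta(K)^c$.
\item[(b)] $Y_k(K)=\emptyset$ for $k>c\log\delta(K)$.
\end{enumerate}
\end{thm}

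\begin{proof}
Choose generators $f_1,\dots,f_s$ of the coordinate ring of $Y_0$, and generators $\tilde f_1,\dots,\tilde f_t$ of that of $\tY_0$. The map $\tY_0\to Y_0$ is finite. So we can enlarge $S$ until it contains $p$ and the following hold.
\begin{itemize}
\item Each $\tilde f_j$ is integral over $\mathcal O_{K_0}[1/S][f_1,\dots,f_s]$.
\item $A$ extends to an abelian scheme over $\mathcal O_{K_0}[1/S][\tilde f_1,\dots,\tilde f_t]$.
\end{itemize}

Let $X$ be the union of the components of $Y_{k_0}$ of genus at least 2. It is an affine curve over $K_0$, and the $f_j$ pull back to it. The image $x$ of $y$ in $Y_{k_0}$ lies in $X(K)$. Thm.~\ref{avoid} gives a prime $v$ of $K$, not over $S$, with $Nv\le\delta(K)^c$, at which all $f_j(x)$ are integral. Let $w$ be a prime of $K'$ over $v$. Then all $\tilde f_j(u)$ are integral at $w$, so $A_u$ has good reduction at $w$. As $Nw\le(Nv)^{|\Gamma|}$, this proves (a).

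At $\tilde y$, the map $\tau_k$ embeds $\mu_{p^k}^{\otimes i}$ in $A_u$ over $K'$. Since $w\nmid p$, Lem.~\ref{weil}(a) gives
\begin{equation}\label{final}
p^k\le\bigl(2(Nv)^{|\Gamma|}\bigr)^{2g}.
\end{equation}
So $k\le c\log\delta(K)$. Increase $c$ until also $c\log2\ge k_0$. This proves (b).
\end{proof}

\subsection{Proof of Thm.~\ref{mainAV}}
Remove finitely many points from $U$ to make it affine. For each removed point $u$, find a prime $\ell>d+1$ such that $A_u$ has good reduction at all primes over $\ell$. Lem.~\ref{weil}(b) bounds the torsion of $A_u$ over all fields of degree at most $d$. So we may assume $U$ is affine.

Let $\tY_k$ be the curve of points of exact order $p^k$ on $A$, with multiplication by $p$ as transition map. Take $\Gamma$ trivial and $i=0$. This is a computable torsion tower with $Y_0=U$. Take $k_0=0$ if $U$ has genus at least 2. Otherwise take $k_0$ from Prop.~\ref{level}. Let $S$ contain all primes up to $d+1$.

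Under either hypothesis in (b), the point $u$ lifts to $Y_{k_0}(K)$. Thm.~\ref{towerthm}(a) and Lem.~\ref{weil}(b) then give $|A_u(K)_{\tors}|\le\delta(K)^c$. This proves (b). If $A_u(K)$ has no point of order $p^{k_0}$, its $p$-primary part has order at most $p^{2gk_0}$. Together with (b), this proves (a). \qed

\section{The levels of a Modular Tower}\label{MT}

Let $G$ be centerless, with $p$ dividing $|G|$.

\subsection{The groups $G_k$}\label{groups}
We recall the notation of \cite[\S3.3]{BF02}. Let $\tilde G\to G$ be the universal $p$-Frattini cover. Its kernel $\ker_0$ is a nontrivial free pro-$p$ group of finite rank. Let $\ker_{k+1}$ be the Frattini subgroup of $\ker_k$, and put $G_k=\tilde G/\ker_k$. Each $p'$ class of $G$ lifts to a unique $p'$ class of $G_k$.

The groups $\ker_s$ are free pro-$p$ as well. For $k\ge s$, the image of $\ker_k$ in $\ker_s^{\rm ab}$ is $p^{k-s}\ker_s^{\rm ab}$. So for $k>s$,
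\begin{equation}\label{ab}
(\ker_s/\ker_k)^{\rm ab}\text{ is a nonzero free }\bZ/p^{k-s}\text{-module}.
\end{equation}
Fix surjections $\psi_k:\ker_0/\ker_k\to\bZ/p^k$.

The $G_k$ are computable. Write $G_k=F/R$ with $F$ free of finite rank. In the finite group $F/R^p[R,R]$, take a subgroup that is minimal among those mapping onto $G_k$. It is the largest Frattini extension of $G_k$ with elementary abelian $p$-group kernel, and that is $G_{k+1}$.

\subsection{Hurwitz curves as a torsion tower}
A \emph{$G_k$-cover} is a connected Galois cover of $\bP^1$ with a given identification of its group with $G_k$. Isomorphisms must respect the group action; this is inner equivalence.

Let $\tH_k$ be the moduli space over $\bQ$ of the $G_k$-covers that are unramified outside $\{0,1,\infty,\lambda\}$ and have inertia groups of order prime to $p$. We allow trivial inertia groups. It is a finite \'etale cover of the $\lambda$-line minus $\{0,1,\infty\}$ \cite{FV91,We98}.

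The group $S_4$ acts on $\tH_k$: permute the four points, then move the first three back to $0,1,\infty$. Put $\sH_k=\tH_k/S_4$. Its points are the classes, modulo ${\rm PGL}_2$, of such covers with an unordered set of four points containing the branch points. Over $\bbQ$ it is the disjoint union of the curves $\sH(G_k,\bfC)^{\inrd}$, as $\bfC$ runs over all choices of four $p'$ classes. A $K$ point on any of these curves gives a $K$ point on $\sH_k$.

As $G$ is centerless, $G$-covers have no automorphisms, and $\tH_0$ carries a universal cover $\mathcal X\to\bP^1\times\tH_0$ \cite{FV91}. Let $A$ be the relative Jacobian of $\mathcal X$ over $\tH_0$.

\begin{prop}\label{MTtower}
The curves $\tH_k$, the group $\Gamma=S_4$ and the abelian scheme $A$ form a computable torsion tower over $\bQ$, with twist $i=1$.
\end{prop}

\begin{proof}
Let $\Omega$ be an algebraic closure of $\bQ(\lambda)$. Take a point of the generic fiber of $\tH_k$ over $\Omega$, represented by a cover $X_k\to\bP^1$. Let $u$ be its image in $\tH_0$. There is a unique isomorphism of $G$-covers from $X_k/(\ker_0/\ker_k)$ to $\mathcal X_u$.

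The inertia groups have order prime to $p$, so $X_k\to\mathcal X_u$ is a connected \'etale cover with group $\ker_0/\ker_k$. Through $\psi_k$ it gives an element of exact order $p^k$ in
$$H^1(\mathcal X_u,\bZ/p^k)=\Hom(\mu_{p^k},A_u).$$
This element depends only on the isomorphism class of $X_k$, and its formation commutes with $\Gal(\Omega/\bQ(\lambda))$. So we have a map from the generic fiber of $\tH_k$ to that of the scheme of embeddings $\mu_{p^k}\to A$. Both schemes are finite \'etale over the normal curve $\tH_0$, so the map extends to all of $\tH_k$. This is $\tau_k$.

It remains to compute the tower. By Riemann's Existence Theorem, the number of these covers over $\Omega$ is the number of generating 4-tuples of $p'$ elements of $G_k$ with product 1, counted up to conjugation. Enumerate covers until that many non-isomorphic ones have appeared. They are all defined over one finite Galois extension of $\bQ(\lambda)$. The way its Galois group permutes their isomorphism classes gives the generic fiber of $\tH_k$, and normalization gives $\tH_k$. The same lists give the transition maps and the action of $S_4$. At level 0, the unique isomorphisms between conjugate covers descend the covers to the generic fiber of $\tH_0$. This gives $\mathcal X$, and so $A$.
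\end{proof}

\subsection{Proof of Thm.~\ref{mainMT}}
Apply Prop.~\ref{level} and Thm.~\ref{towerthm}(b) to the tower of Prop.~\ref{MTtower}. They give a computable $c$ such that, for $K$ of degree at most $d$,
\begin{equation}\label{empty}
\sH_k(K)=\emptyset\quad\text{for }k>c\log\delta(K).
\end{equation}
This contains the assertion for every $\bfC$. \qed

\begin{exmp}[The tower for $A_5$, four 3-cycles and $p=2$]
Level 1 has two components, of genus 12 and 9 \cite[\S8.1]{BF02}. So we may take $k_0=1$. The covers at level 0 have genus 21. They have good reduction at any prime not dividing 30 where the $j$-invariant of the branch points is integral \cite{We98}.

Suppose a $K$ point $x$ of level 1 lifts to level $k$. By \eqref{final},
$$k\le42+1008\log_2Nv$$
for every prime $v\nmid30$ at which $j(x)$ is integral. Theorem~9.1 of \cite{BF02} gives a finite set of possible $x$, with no information on these primes. Thm.~\ref{avoid}, applied with the single function $j$, provides such a prime of norm at most $\delta(K)^c$, whatever $x$ may be.
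\end{exmp}

\subsection{More branch points, moving along a curve}
Let $U_r$ be the space of sets of $r$ distinct points of $\bP^1$.

\begin{prop}\label{anyr}
Let $T\to U_r$ be a morphism from an affine curve over $K_0$. From $G$, $p$, this morphism and $d$, one can compute $c$ with the following property. Let $K\supset K_0$ have degree at most $d$. Suppose $G_k$ has a regular realization over $K$ with $p'$ classes, whose branch set is the image of a point of $T(K)$. Then $k\le c\log\delta(K)$.
\end{prop}

\begin{proof}
Let $\tY_k$ be the pullback to $T$ of the inner Hurwitz space of $G_k$-covers with $p'$ inertia groups. Take $\Gamma$ trivial. The proof of Prop.~\ref{MTtower} applies, with the function fields of $T$ in place of $\bQ(\lambda)$. It shows that this is a computable torsion tower. Apply Prop.~\ref{level} and Thm.~\ref{towerthm}(b).
\end{proof}

For the full tower with $r\ge5$, the proof of Thm.~\ref{avoid} loses both of its geometric inputs. The boundary is no longer a finite set of known points. We also know no suitable abelian scheme on the completed level.

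\appendix
\section{Regular realizations with at most four branch points}

We prove Cor.~\ref{mainRIGP}. The reduction to $p'$ classes is a quantitative form of an argument of Fried and Kopeliovich \cite[Thm.~4.4]{FK97}. Suppose $G_k$, $k\ge1$, has a regular realization over $K$ with at most four branch points, where $K$ has degree at most $d$. If necessary, add $K$-rational points to the branch set to make four.

\subsection{The level where $p$ first divides an inertia order}
Let $s\le k$ be the largest integer for which the quotient $G_s$-cover has inertia groups of order prime to $p$. If there is none, put $s=0$. When there is one, that cover gives a $K$ point on $\sH_s$. So in both cases \eqref{empty} gives
\begin{equation}\label{sbound}
s\le c\log\delta(K).
\end{equation}
If $s=k$ we are done, so assume $s<k$.

We claim that some inertia generator $g\in G_k$ has a power $h$ that lies in $\ker_s/\ker_k$ but not in $\ker_{s+1}/\ker_k$. Suppose first that the $G_s$-cover has $p'$ inertia groups. Then some $g$ has order divisible by $p$ in $G_{s+1}$, and we take for $h$ the $p$-part of $g$. Otherwise $s=0$, and some $g$ has order $m$ in $G$ with $p\mid m$. By \cite[Lem.~4.1]{FK97}, its order in $G_1$ is $pm$. We take $h=g^m$.

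\subsection{Applying the Branch Cycle Lemma}
Let $M=(\ker_s/\ker_k)^{\rm ab}$. By \eqref{ab} this is free over $\bZ/p^{k-s}$. The image of $h$ is not in $pM$, so it has order $p^{k-s}$. Conjugation by $G_k$ acts on $M$ through $G_s$, whose exponent divides $|G|p^s$.

Let $\chi$ be the cyclotomic character, and let $\sigma\in G_K$ fix the branch point of $g$. By the Branch Cycle Lemma \cite[\S3.2]{BF02}, $g^{\chi(\sigma)}$ is conjugate to $g$. So $h^{\chi(\sigma)}$ is conjugate to $h$. Looking in $M$, we get
$$\chi(\sigma)^{|G|p^s}\equiv1\bmod p^{k-s}.$$
These values $\chi(\sigma)$ form a subgroup of index at most $4d$ in $(\bZ/p^{k-s})^*$. So $(4d)!\,|G|p^s$ kills $(\bZ/p^{k-s})^*$. If $k-s\ge2$, that group has an element of order $p^{k-s-2}$. In all cases, then,
$$k\le2s+2+\log_2\bigl((4d)!\,|G|\bigr).$$
With \eqref{sbound}, this gives $k\le c\log\delta(K)$ for a computable $c$. \qed

\end{document}
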